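\documentclass[11pt,a4paper]{article}
\usepackage[text={160mm,254mm},centering]{geometry}
\usepackage{parskip,hyperref,amsthm,amsmath,amssymb,microtype}

\renewcommand{\mathbb}{\mathbf}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remarks}
\renewcommand{\section}{\subsection}
\renewcommand{\thesubsection}{\arabic{subsection}}

\newcommand{\HH}{\mathrm{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sw}{Sw}
\title{On sums of Betti numbers of wildly ramified sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

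\begin{document}
\maketitle

\begin{abstract}
\noindent
A lisse \'etale sheaf \(\cF\) on the complement of an arbitrary
hypersurface in \(\mathbb{P}^{n}\), in characteristic \(p\), has total
Betti number at most \((\deg R)^{n}\rk\cF\), where \(R\) records the
conductors of \(\cF\) at the generic points of the hypersurface.  The
bound is asymptotically sharp and independent of \(p\).  We extend it
to all smooth projective varieties, and deduce that the intersection
cohomology of any projective variety, with any coefficients, is
controlled by a general curve section.
\end{abstract}

\section{Introduction}

Let \(k\) be an algebraically closed field of characteristic \(p>0\),
let \(\ell\neq p\) be a prime, and let \(\Lambda\) be either
\(\overline{\mathbb{Q}}_{\ell}\) or a finite field of characteristic
\(\ell\).  For a constructible complex \(\cK\) of \(\Lambda\)-sheaves
on a variety \(W\) over \(k\), put
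\[
B(W,\cK) := \sum_{i}\dim \HH^{i}(W;\cK).
\]
Katz \cite{k2} asked for a bound on \(B(W,\mathbb{Q}_{\ell})\), for
affine \(W\), that involves only the number and the degrees of the
equations.  Zhang \cite{z} found one, and Wan and Zhang \cite{wz}
sharpened Katz's bounds for compact supports.  These bounds depend
neither on \(p\) nor on \(\ell\), and their arithmetic applications
rest on this uniformity.

Once coefficients are allowed, wild ramification has to enter.  Let
\(X\) be a smooth projective variety of dimension \(n\), let
\(D=\bigcup D_{i}\) be a divisor with arbitrary singularities, and let
\(\cF\) be a lisse sheaf on \(U=X\setminus D\).  Let \(r_{i}\geqslant1\)
be the non-logarithmic Abbes--Saito conductor \cite{as} of \(\cF\) at
the generic point of \(D_{i}\).  Concretely, \(r_{i}-1\) is the largest
slope of \(\cF\) on a general curve crossing \(D_{i}\)
\cite[Corollary~3.9]{s1}.  We call \(R=\sum r_{i}D_{i}\) the
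\emph{conductor divisor} of \(\cF\).  For tame \(\cF\) it is just
\(D\).  Katz's question now takes the following form.

\begin{question}
Is there an explicit bound for \(B(U,\cF)\) in terms of \(\rk\cF\) and
the degree of \(R\), valid for all \(p\) and \(\ell\)?
\end{question}

For curves, the Grothendieck--Ogg--Shafarevich formula gives the
answer.  In higher dimension, Kato \cite{ka} and Saito \cite{s1}
computed the Euler characteristic from generic ramification data when
\(D\) has normal crossings and the ramification is clean, or
non-degenerate, at every point.  Without such hypotheses it is not
determined by these data.

The closest earlier result is due to Hu and Teyssier \cite{ht}.  They
proved that
\begin{equation}\label{eq:ht}\tag{HT}
B(U,\cF)\leqslant P_{X,D}(c)\rk\cF,
\end{equation}
where \(c\) is the largest logarithmic conductor of \(\cF\) and
\(P_{X,D}\) is a polynomial of degree \(n\).  It can be chosen uniformly
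when \((X,D)\) varies in a family over a field of characteristic \(p\).
They make it explicit, and independent of \(p\), for
\(U=\mathbb{A}^{n}\).

We answer the question as follows.

\begin{theorem}\label{theorem:projective}
Let \(D\subset\mathbb{P}^{n}_{k}\) be any hypersurface, and let \(\cF\)
be a lisse sheaf on \(U=\mathbb{P}^{n}_{k}\setminus D\) with conductor
divisor \(R\).  Then
\[
B(U,\cF)\leqslant (\deg R)^{n}\rk\cF .
\]
\end{theorem}

On other varieties, the only correction comes from the canonical class.

\begin{theorem}\label{theorem:general}
Let \(X\subset\mathbb{P}^{N}_{k}\) be smooth and projective of dimension
\(n\), with hyperplane class \(H\).  Let \(\cF\) be lisse on
\(j\colon U=X\setminus D\hookrightarrow X\), and let \(R\) be a
\(\mathbb{Q}\)-divisor with support \(D\) that is at least the conductor
divisor.  Suppose that \(R\sim_{\mathbb{Q}}\rho H\) for some \(\rho>0\),
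and put \(A=R+K_{X}+(N+1)H\).  Then:
\begin{itemize}
\item[(a)] \(B(U,\cF)\leqslant A^{n}\rk\cF\);
\item[(b)] \(B(X,\cP)\leqslant 2(n+1)A^{n}\rk\cF\) for every subquotient
\(\cP\) of the perverse sheaf \(j_{!}\cF[n]\).
\end{itemize}
\end{theorem}

Theorem~\ref{theorem:projective} is the case \(N=n\) of (a), where
\(A=R\).  The condition \(R\sim_{\mathbb{Q}}\rho H\) costs little.  If
\(R\) is ample, it holds for a suitable embedding.  In general it holds
after enlarging \(D\) and \(R\).  The original \(j_{!}\cF[n]\) is a
quotient of the new one, so (b) bounds its cohomology.

Part (b) gives a statement about singular varieties that does not
mention ramification.

\begin{theorem}\label{theorem:curve}
Let \(Z\subset\mathbb{P}^{N}_{k}\) be an irreducible projective variety
of dimension \(n\geqslant1\), and let \(\cF\) be lisse on a smooth dense
open subset.  Let \(C\) be a general linear section of \(Z\) of
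dimension one.  Put \(a=\deg Z\cdot\rk\cF\) and
\(b=\dim\mathrm{IH}^{1}(C;\cF)\).  Then
\[
\sum_{i}\dim\mathrm{IH}^{i}(Z;\cF)\leqslant 2(n+1)\,a\,(2a+b)^{n}.
\]
\end{theorem}

\begin{remark}
(i) The leading term \(R^{n}\rk\cF\) cannot be lowered.  For the
constant sheaf and a smooth \(D\subset\mathbb{P}^{n}\) of degree
\(\rho\), we have
\(|\chi(U)|=((\rho-1)^{n+1}+(-1)^{n})/\rho\sim\rho^{n}\).  When
\(\mathcal{O}(D)\) is very ample, Proposition~\ref{proposition:twist}
with \(M=1\) gives rank one sheaves on the fixed variety \(U\) with
\(R=qD\) and \(|\chi(U;\cF)|\sim R^{n}\), as \(q\) runs through the
powers of \(p\).

(ii) The theory of Sawin, Forey, Fres\'an and Kowalski \cite{sffk}
takes as input the \emph{complexity} of a sheaf, the largest total Betti
number of a general linear section.  Theorem~\ref{theorem:projective}
bounds the complexity of \(j_{!}\cF\) by \((\deg R)^{n}\rk\cF\).  Thus
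it can be estimated, uniformly in \(p\), from the restriction of \(\cF\)
to one general line.

(iii) Suppose that the data of Theorem~\ref{theorem:projective} are
defined over a field with \(Q\) elements, and that \(\cF\) is pure of
weight zero, geometrically irreducible and geometrically nonconstant.
By Deligne's theory of weights, the sum of its Frobenius traces over the
rational points of \(U\) has absolute value at most
\((\deg R)^{n}\rk\cF\cdot Q^{n-1/2}\).

(iv) Our bounds use only the largest slope along each \(D_{i}\).  They
are the same for all \(\ell\), but we do not prove the conjectured
independence of \(\ell\) of the Betti numbers themselves.
\end{remark}

On affine space, the method gives the exact optimum in \eqref{eq:ht}.

\begin{theorem}\label{theorem:affine}
Let \(c\geqslant2\) be an integer prime to \(p\).  If \(\cF\) is lisse
on \(\mathbb{A}^{n}_{k}\), with logarithmic conductor at most \(c\)
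along the hyperplane at infinity, then
\[
B(\mathbb{A}^{n},\cF)\leqslant (c-1)^{n}\rk\cF .
\]
\end{theorem}

Equality holds for the Artin--Schreier sheaf of a general polynomial of
degree \(c\) \cite[Th\'eor\`eme~8.4]{d}.

Several ingredients of the proofs are borrowed.  The reduction to Euler
characteristics is Katz's \cite{k2}, in the form used by Zhang \cite{z}.
The specialization inequality comes from Wan and Zhang \cite{wz}.
Twisting by a more ramified Artin--Schreier sheaf is the starting point
of Hu and Teyssier \cite{ht}, and the Kummer covers are those of Bloch
and Gieseker \cite{bg}.  The new point is the choice of twist.  We use
the multivalued phase \(g/f^{q/M}\), where \(f\) cuts out a multiple of
\(R\) and \(q\) is a power of \(p\).  Its denominator has zero
differential, so it behaves in the same way at smooth and singular
points of \(D\).  Its polar divisor can be taken arbitrarily close to
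\(R\), so nothing is lost.

\section{The proofs}

Enlarging \(\Lambda\), we fix a nontrivial character
\(\psi\colon\mathbb{F}_{p}\to\Lambda^{\times}\), and write
\(\cL_{\psi}(g)\) for the Artin--Schreier sheaf of a function \(g\).
``General'' means in a dense open subset of the parameter space.  Betti
numbers are constructible in families, so they have general values.  By
\cite{l2}, we need not distinguish \(\chi\) from \(\chi_{c}\).

By a \emph{test curve} for a divisor \(D\subset X\) we mean a morphism
\(\gamma\colon C\to X\) from a smooth curve, with \(\gamma^{-1}(D)\)
finite, together with a point \(x\in\gamma^{-1}(D)\).  Generic
conductors control all test curves.

\begin{theorem*}[Hu {\cite[Theorems~1.4 and 1.5]{h}}]
Let \(X\) be smooth, and let \(\cF\) be lisse on \(X\setminus D\) with
conductor divisor at most \(R\).  For every test curve,
\begin{equation}\label{eq:bounded}
\text{every slope of }\gamma^{*}\cF\text{ at }x\text{ is at most }
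\mult_{x}(\gamma^{*}R)-1 .
\end{equation}
If \(D\) is smooth and the logarithmic conductor is at most \(c\), these
slopes are at most \(c\mult_{x}(\gamma^{*}D)\).
\end{theorem*}

Inequality \eqref{eq:bounded} is the only property of \(R\) used in the
proof of Theorem~\ref{theorem:general}.  We also use a theorem of
Deligne \cite[\S2]{i}: if \(\nu\colon W'\to W\) is an \'etale Galois
cover whose group has order \(m\) prime to \(p\), and \(\cG\) is lisse,
then
\begin{equation}\label{eq:tame}
\chi(W';\nu^{*}\cG)=m\,\chi(W;\cG).
\end{equation}

\subsubsection*{Hyperplane sections and specialization}

Let \(W\) be affine, with a quasi-finite morphism to
\(\mathbb{P}^{N}\), and let \(\cP\) be perverse on \(W\).  Let \(W^{i}\)
be the preimage of a general linear subspace of codimension \(i\).  Then
\(\cP^{i}=\cP|_{W^{i}}[-i]\) is perverse.  Put
\[
h_{i}=\dim\HH^{0}(W^{i};\cP^{i}),\qquad x_{i}=\chi(W^{i};\cP^{i}).
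\]

\begin{lemma}[Katz, Zhang]\label{lemma:katz}
We have \(B(W,\cP)\leqslant\sum_{i}h_{i}\) and
\(h_{i}\leqslant x_{i}+x_{i+1}\).
\end{lemma}

\begin{proof}
By Artin vanishing, \(\HH^{a}(W;\cP)=0\) for \(a>0\).  By Deligne's weak
Lefschetz theorem \cite[Corollary~A.5]{k1}, the map
\(\HH^{a}(W;\cP)\to\HH^{a}(W^{1};\cP)\) is injective for \(a=-1\) and
bijective for \(a<-1\).  Iterating, \(\HH^{-i}(W;\cP)\) embeds in
\(\HH^{0}(W^{i};\cP^{i})\), which gives the first inequality.  The same
two facts give
\[
x_{0}+x_{1}=h_{0}+\dim\HH^{-1}(W^{1};\cP)-\dim\HH^{-1}(W;\cP)\geqslant h_{0}.
\]
Apply this to each \(\cP^{i}\).
\end{proof}

The next lemma is a form of the specialization principle of \cite{wz}.

\begin{lemma}\label{lemma:special}
Let \(W\) be smooth and affine of pure dimension \(n\), and let \(\cG\)
be lisse on \(W\).  Let \(V\) be a finite-dimensional space of regular
functions such that the evaluation map \(\varphi\colon W\to V^{\vee}\)
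is quasi-finite.  For general \(g\in V\), the cohomology
\(\HH^{*}_{c}(W;\cG\otimes\cL_{\psi}(g))\) is concentrated in degree
\(n\), and for every \(g_{0}\in V\),
\[
\dim\HH^{n}_{c}(W;\cG\otimes\cL_{\psi}(g_{0}))\leqslant
\dim\HH^{n}_{c}(W;\cG\otimes\cL_{\psi}(g)).
\]
\end{lemma}

\begin{proof}
Since \(\varphi\) is affine and quasi-finite, \(R\varphi_{!}\cG[n]\) is
perverse.  So is its Fourier transform \(\cK\) on \(V\) \cite{kl}, whose
stalk at \(g\) is
\(R\Gamma_{c}(W;\cG\otimes\cL_{\psi}(g))[n+\dim V]\).  On a dense open
subset, \(\cK\) is concentrated in degree \(-\dim V\).  Moreover
\(\mathcal{H}^{-\dim V}(\cK)\) has no nonzero sections supported on a
proper closed subset.  Hence each of its stalks embeds in the generic
stalk.
\end{proof}

\subsubsection*{A twist that hides the ramification}

Let \(Y\) be smooth and projective of pure dimension \(n\), with a very
ample line bundle \(L\).  Let \(M\geqslant1\) be prime to \(p\), and let
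\(q>1\) be a power of \(p\).  Let \(f\in\HH^{0}(Y,L^{M})\) be a section
whose zero scheme \(E\) is a divisor.  Define:
\begin{itemize}
\item \(W=Y\setminus E\), an affine variety;
\item \(\nu\colon W'\to W\), the \(\mu_{M}\)-torsor of local sections
\(w\) of \(L\) with \(w^{M}=f\);
\item for \(g\in\HH^{0}(Y,L^{q})\), the lisse sheaf
\(\cT_{g}=\nu_{*}\cL_{\psi}(g/w^{q})\) on \(W\), of rank \(M\).
\end{itemize}

\begin{proposition}\label{proposition:twist}
Let \(\cG\) be lisse of rank \(r\) on \(W\).  Suppose that for every
test curve for \(E\), with \(e=\mult_{x}(\gamma^{*}E)\),
\begin{itemize}
\item[(a)] \(e<qe-M\), and
\item[(b)] every slope of \(\gamma^{*}\cG\) at \(x\) is less than
\(qe/M-1\).
\end{itemize}
Then, for general \(g\),
\begin{equation}\label{eq:exact}
(-1)^{n}\chi(W;\cG\otimes\cT_{g})=rM\int_{Y}c_{n}(\Omega^{1}_{Y}\otimes L^{q}).
\end{equation}
Moreover, \(\dim\HH^{n}(W';\nu^{*}\cG)\) is at most the right-hand side.
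\end{proposition}

We use the singular support \(SS\) of Beilinson and the characteristic
cycle \(CC\) of Saito, together with two criteria stated for finite
\(\Lambda\).  We abbreviate ``universally locally acyclic'' to ULA.

\begin{theorem*}[Deligne--Laumon {\cite[Th\'eor\`eme~2.1.1]{l1}}]
Let \(Q\to S\) be a smooth separated morphism of relative dimension one
between smooth varieties.  Let \(E\subset Q\) be a closed subscheme,
finite and flat over \(S\), and let \(\cG\) be lisse of constant rank on
\(Q\setminus E\).  If
\(\sum_{x\in E_{s}}(\rk\cG+\Sw_{x}(\cG|_{Q_{s}}))\) is independent of
\(s\in S(k)\), then \(Q\to S\) is ULA relative to the extension by zero
of \(\cG\).
\end{theorem*}

\begin{theorem*}[Beilinson {\cite[Theorem~3.2]{b}}; see also {\cite[\S3]{s2}}]
Let \(Y\) be a smooth closed subvariety of a projective space
\(\mathbb{P}\), and let \(\cK\) be a constructible complex on \(Y\).
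Let \(Q\subset Y\times\mathbb{P}^{\vee}\) be the universal hyperplane
section, and let \(\Pi\) be a hyperplane meeting \(Y\) transversally at
\(y\).  If \(Q\to\mathbb{P}^{\vee}\) is ULA near \((y,\Pi)\) relative to
the pull-back of \(\cK\), then no nonzero covector conormal to
\(Y\cap\Pi\) at \(y\) lies in \(SS(\cK)\).
\end{theorem*}

\begin{proof}[Proof of Proposition~\ref{proposition:twist}]
The case \(n=0\) is trivial, so let \(n\geqslant1\).  Reducing a lattice
modulo \(\ell\) changes neither slopes nor Euler characteristics.  In
proving \eqref{eq:exact} we may therefore assume that \(\Lambda\) is
finite.

The transition functions of \(L^{q}\) are \(p\)-th powers, so \(dg\) is
a well-defined section of \(\Omega^{1}_{Y}\otimes L^{q}\).  These
sections generate that bundle.  Indeed, for sections \(s,t\) of \(L\) we
have \(d(s^{q-1}t)=s^{q}d(t/s)\), and \(L\) is very ample.  The bundle
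has rank \(n>\dim E\).  Hence, for general \(g\), \emph{the section
\(dg\) vanishes nowhere on \(E\)}.  Fix such a \(g\), and let \(\cK\) be
the extension by zero of \(\cG\otimes\cT_{g}\) to \(Y\).

\emph{Step 1: curves.}  Consider a test curve such that
\(\gamma^{*}dg\) does not vanish at \(x\).  We claim that
\begin{equation}\label{eq:total}
\rk(\cG\otimes\cT_{g})+\Sw_{x}\gamma^{*}(\cG\otimes\cT_{g})=rqe .
\end{equation}
Let \(t\) be a uniformizer at \(x\).  Units of \(k[[t]]\) have \(M\)-th
roots, so we can trivialize \(\gamma^{*}L\) over \(k[[t]]\) in such a
way that \(f=t^{e}\).  Then \(g=\sum g_{i}t^{i}\) with \(g_{1}\neq0\).
After the tame base change \(t=\tau^{M}\), the sheaf \(\cT_{g}\) becomes
the direct sum, over \(\zeta\in\mu_{M}\), of the Artin--Schreier sheaves
of
\[
\zeta^{-q}\bigl(g_{0}\tau^{-qe}+g_{1}\tau^{M-qe}+g_{2}\tau^{2M-qe}+\cdots\bigr).
\]
The first term is Artin--Schreier equivalent to a multiple of
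\(\tau^{-e}\).  By (a), the term \(g_{1}\tau^{M-qe}\) then has the
highest pole, and its order \(qe-M\) is prime to \(p\).  So all slopes
of \(\gamma^{*}\cT_{g}\) equal \(qe/M-1\).  By (b), the same is true of
\(\gamma^{*}(\cG\otimes\cT_{g})\), which has rank \(rM\).  This proves
\eqref{eq:total}.

\emph{Step 2: the singular support.}  Write \(E=\sum e_{i}E_{i}\), and
let \(\Gamma_{i}\subset T^{*}Y|_{E_{i}}\) be the line subbundle spanned
by \(dg\).  It is irreducible of dimension \(n\), and isomorphic to
\(L^{-q}|_{E_{i}}\).  We claim that
\[
SS(\cK)\subset T^{*}_{Y}Y\cup\bigcup\Gamma_{i}.
\]
This is clear over \(W\), and for \(n=1\).  Let \(n\geqslant2\), let
\(y\in E\), and let \(\xi\in T^{*}_{y}Y\) be a covector that is not a
multiple of \(dg(y)\).  Embed \(Y\) in a projective space \(\mathbb{P}\)
by \(L^{2}\).  The sections of \(L^{2}\) vanishing to order two at \(y\)
have no other common zero.  So there is a hyperplane \(\Pi\) through
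\(y\), with conormal direction \(\xi\) on \(Y\), that contains no
component of \(E\).

Let \(u_{1},\ldots,u_{n-2}\) be general affine linear functions
vanishing at \(y\), on an affine chart of \(\mathbb{P}\) containing
\(y\).  Near \(y\) they cut out on \(Y\cap\Pi\) a smooth curve that
meets \(E\) only at \(y\), and on which \(dg\) does not vanish.  After
shrinking the universal hyperplane section \(Q\) around \((y,\Pi)\), the
morphism
\[
(\mathrm{pr},u_{1},\ldots,u_{n-2})\colon Q\longrightarrow
S=\mathbb{P}^{\vee}\times\mathbb{A}^{n-2}
\]
is therefore smooth of relative dimension one, and \(dg\) vanishes
nowhere on its fibres.  The pull-back \(E_{Q}\) of \(E\) is a Cartier
divisor, quasi-finite over \(S\), hence flat.  After \'etale
localization it is finite over \(S\).

By \eqref{eq:total}, the sum in the Deligne--Laumon theorem equals
\(rq\deg(E_{Q}/S)\) on every fibre.  So \(Q\to S\) is ULA near
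\((y,\Pi)\) relative to the pull-back of \(\cK\).  This persists after
composing with the smooth projection \(S\to\mathbb{P}^{\vee}\)
\cite[Th.~finitude, Appendice, 2.7]{sga}.  By Beilinson's criterion,
\(\xi\notin SS(\cK)\).

\emph{Step 3: the Euler characteristic.}  By Step~2,
\[
CC(\cK)=(-1)^{n}\Bigl(rM\,[T^{*}_{Y}Y]+\sum m_{i}[\Gamma_{i}]\Bigr)
\]
for some integers \(m_{i}\).  A general curve section \(C\subset Y\)
meets \(\bigcup E_{i}\) transversally at smooth points, and \(dg|_{C}\)
does not vanish there.  Its inclusion is thus properly transversal to
\(T^{*}_{Y}Y\cup\bigcup\Gamma_{i}\), so \(CC\) commutes with restriction
to \(C\) \cite[Theorem~7.6]{s2}.  On a curve, the multiplicity of a
cotangent fibre in the characteristic cycle of an extension by zero is,
up to sign, the rank plus the Swan conductor.  Hence
\(m_{i}=rqe_{i}\) by \eqref{eq:total}.

Put \(\lambda=c_{1}(L^{q})\).  Then
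\(\sum m_{i}[E_{i}]=rq[E]=rM\lambda\).  The intersection number of
\(\Gamma_{i}\) with the zero section is
\[
\int_{E_{i}}c_{n-1}(\Omega^{1}_{Y}|_{E_{i}}/\Gamma_{i})
=\int_{E_{i}}\sum_{a=0}^{n-1}c_{a}(\Omega^{1}_{Y})\lambda^{n-1-a}.
\]
The index formula \cite[Theorem~7.13]{s2} says that \(\chi(Y;\cK)\) is
the intersection number of \(CC(\cK)\) with the zero section.  Therefore
\[
(-1)^{n}\chi(Y;\cK)=rM\int_{Y}\sum_{a=0}^{n}c_{a}(\Omega^{1}_{Y})\lambda^{n-a}
=rM\int_{Y}c_{n}(\Omega^{1}_{Y}\otimes L^{q}).
\]
This is \eqref{eq:exact}.

\emph{Step 4: removing the twist.}  Now \(\Lambda\) is again arbitrary.
The dual \(\cG^{\vee}\) also satisfies (b).  Apply
Lemma~\ref{lemma:special} to \(\nu^{*}\cG^{\vee}\) on \(W'\), with
\(V=\{g/w^{q}\}\) and \(g_{0}=0\).  The evaluation map is quasi-finite
because \(L^{q}\) is very ample.  We find that
\(\dim\HH^{n}_{c}(W';\nu^{*}\cG^{\vee})\) is at most the right-hand side
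of \eqref{eq:exact}.  Poincar\'e duality concludes the proof.
\end{proof}

\subsubsection*{Upper bounds in general}

Proposition~\ref{proposition:twist} requires an \(M\)-th root of
\(\mathcal{O}(E)\).  We obtain one on a Kummer cover, and let the degree
of the cover tend to infinity.

Keep the notation of Theorem~\ref{theorem:general}.  Choose coordinates
on \(\mathbb{P}^{N}\) so that every intersection of coordinate
hyperplanes is transversal to \(X\).  These hyperplanes cut out a normal
crossings divisor \(\Delta\) on \(X\).  For a \(\mathbb{Q}\)-divisor
\(S\), put
\[
\Phi(S)=\int_{X}\sum_{a=0}^{n}c_{a}(\Omega^{1}_{X}(\log\Delta))\,S^{n-a}.
\]

\begin{proposition}\label{proposition:euler}
We have \(|\chi(U\setminus\Delta;\cF)|\leqslant\Phi(R)\rk\cF\).
\end{proposition}

This is an inequality of Grothendieck--Ogg--Shafarevich type.  It is an
equality, for instance, when \(\cF\) is constant and \(R=D\) is smooth
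and transversal to \(\Delta\).

\begin{proof}
Put \(r=\rk\cF\).  Write \(R=\theta E_{0}\), where \(\theta>0\) is
rational and \(E_{0}\) is the divisor of a section \(f_{0}\) of
\(\mathcal{O}_{X}(d)\).  Fix \(\varepsilon>0\).  Choose a power \(q\) of
\(p\) and an integer \(M\) prime to \(p\) with
\[
q>1+1/\varepsilon,\qquad (1+\varepsilon)\theta<q/M<(1+2\varepsilon)\theta .
\]
Any large enough \(q\) admits such an \(M\).  Put \(R'=(q/M)E_{0}\).

Let \(m\) be a multiple of \(M\) prime to \(p\).  Let \(Y\) be the
preimage of \(X\) under the endomorphism of \(\mathbb{P}^{N}\) that
raises each coordinate to the \(m\)-th power.  By transversality \(Y\)
is smooth, and \(\pi\colon Y\to X\) is finite of degree \(m^{N}\).  Take
\[
L=\mathcal{O}_{Y}(dm/M),\qquad f=\pi^{*}f_{0},\qquad \cG=\pi^{*}\cF,
\]
so that \(W=\pi^{-1}(U)\) and \(c_{1}(L^{q})=\pi^{*}R'\).

On a test curve for \(E=\pi^{*}E_{0}\), the pull-back of \(R\) has
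multiplicity \(\theta e\).  This is at least \(1\), because all
coefficients of \(R\) are.  Hence
\[
(q-1)e/M>(1-1/q)(1+\varepsilon)>1,
\]
which is condition (a).  By \eqref{eq:bounded}, the slopes of \(\cG\)
are at most \(\theta e-1<qe/M-1\), which is condition (b).  Both
conditions pass to a general linear section \(Y^{i}\subset Y\) of
codimension \(i\).  Apply Lemma~\ref{lemma:katz} to \(\nu^{*}\cG[n]\) on
\(W'\), and bound each \(h_{i}\) by Proposition~\ref{proposition:twist}.
This gives
\begin{equation}\label{eq:cover}
|\chi(W';\nu^{*}\cG)|\leqslant
rM\sum_{i=0}^{n}\int_{Y^{i}}c_{n-i}(\Omega^{1}_{Y^{i}}\otimes L^{q}).
\end{equation}

We estimate both sides as \(m\to\infty\), with \(q\) and \(M\) fixed.
Consider the stratum of \(X\) where a given set of \(i\) coordinates
vanishes and the others do not.  Its reduced preimage in \(Y\) is a
\(\mu_{m}^{N-i}\)-torsor over it.  By \eqref{eq:tame},
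\[
\chi(W';\nu^{*}\cG)=M\chi(W;\cG)=Mm^{N}\chi(U\setminus\Delta;\cF)+O(m^{N-1}).
\]
For the right-hand side, let
\(\eta=c_{1}(\mathcal{O}_{Y}(1))=\pi^{*}H/m\).  The bundle
\(\pi^{*}\Omega^{1}_{X}(\log\Delta)\) is the logarithmic cotangent
bundle of \(Y\) along its \(N+1\) coordinate hyperplanes.  Thus
\[
c(\Omega^{1}_{Y^{i}})=\pi^{*}c(\Omega^{1}_{X}(\log\Delta))\,(1-\eta)^{N+1-i}\big|_{Y^{i}},
\qquad [Y^{i}]=\eta^{i}.
\]
It follows that the integral with \(i=0\) in \eqref{eq:cover} is
\(m^{N}\Phi(R')+O(m^{N-1})\), and that the others are \(O(m^{N-1})\).
Dividing by \(Mm^{N}\) and passing to the limit, we obtain
\(|\chi(U\setminus\Delta;\cF)|\leqslant r\,\Phi(R')\).  Finally, let
\(\varepsilon\to0\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:general}]
The variety \(U\) is affine.  Let \(x_{i}\) be the numbers of
Lemma~\ref{lemma:katz} for \(\cF[n]\) on \(U\), and put
\(\beta_{i}=x_{i}+x_{i+1}\geqslant0\).  Choose general coordinates.  By
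inclusion--exclusion and Pascal's rule,
\[
(-1)^{n}\chi(U\setminus\Delta;\cF)=\sum_{i=0}^{n}\binom{N+1}{i}x_{i}
=\sum_{i=0}^{n}\binom{N}{i}\beta_{i}\geqslant\sum_{i=0}^{n}\beta_{i}.
\]
The bundle \(\Omega^{1}_{X}(\log\Delta)\) is a quotient of the
logarithmic cotangent bundle of \(\mathbb{P}^{N}\), which is trivial.
So it is globally generated, and its Schur classes have nonnegative
degree \cite[Example~12.1.7]{f}.  By Pieri's rule this gives
\(c_{a}R^{n-a}\leqslant c_{1}^{a}R^{n-a}\), where
\(c_{1}=K_{X}+(N+1)H\) is nef.  Hence \(\Phi(R)\leqslant A^{n}\), and
Proposition~\ref{proposition:euler} yields
\begin{equation}\label{eq:cells}
\sum_{i}\beta_{i}\leqslant A^{n}\rk\cF .
\end{equation}
Part (a) now follows from Lemma~\ref{lemma:katz}.

For (b), let \(X=X^{0}\supset X^{1}\supset\cdots\) be general linear
sections.  For a perverse sheaf \(\cP\) on \(X\), put
\[
\delta_{i}(\cP)=(-1)^{i}\bigl(\chi(X^{i};\cP)-2\chi(X^{i+1};\cP)+\chi(X^{i+2};\cP)\bigr).
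\]
Apply Lemma~\ref{lemma:katz} to the affine varieties
\(X^{a}\setminus X^{a+1}\).  It shows that
\(\delta_{i}(\cP)\geqslant0\), and that
\(B(X^{a}\setminus X^{a+1},\cP)\leqslant\sum_{i\geqslant a}\delta_{i}(\cP)\).
For a general hyperplane section \(\iota\) we have
\(\iota^{!}\cP\simeq\iota^{*}\cP(-1)[-2]\).  The localization sequences
therefore give
\[
B(X,\cP)\leqslant\sum_{a=0}^{n}B(X^{a}\setminus X^{a+1},\cP)
\leqslant(n+1)\sum_{i}\delta_{i}(\cP).
\]
Each \(\delta_{i}\) is additive and nonnegative on perverse sheaves.  So
if \(\cP\) is a subquotient of \(j_{!}\cF[n]\), then
\(\delta_{i}(\cP)\leqslant\delta_{i}(j_{!}\cF[n])=\beta_{i}+\beta_{i+1}\).
We conclude by \eqref{eq:cells}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:curve}]
Let \(\pi\colon Z\to\mathbb{P}^{n}\) be a general linear projection, and
let \(\cP\) be the direct image of the intersection complex of \(\cF\).
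Since \(\pi\) is finite, \(\cP=j_{!*}\cG[n]\) for a lisse sheaf \(\cG\)
of rank at most \(a\) on an open subset
\(j\colon U\hookrightarrow\mathbb{P}^{n}\).  We must bound
\(B(\mathbb{P}^{n},\cP)\).  Take \(U\) as large as possible.  If
\(U=\mathbb{P}^{n}\), then \(\cG\) is constant and
\(B(\mathbb{P}^{n},\cP)\leqslant(n+1)a\).  Otherwise, by purity of the
branch locus, the complement \(D\) is a hypersurface, and \(\cG\) is
ramified along each of its components.

Let \(\Sigma\subset\mathbb{P}^{n}\) be a general line, so that
\(C=\pi^{-1}\Sigma\) is a general curve section.  Intermediate extension
commutes with general linear sections.  Hence
\(\mathcal{M}=\cP|_{\Sigma}[-n]\) is the middle extension of
\(\cG|_{\Sigma\cap U}\), and \(\dim\HH^{1}(\Sigma;\mathcal{M})=b\).
Write \(\operatorname{drop}_{x}=\rk\cG-\dim\mathcal{M}_{x}\).  At a
point \(x\in\Sigma\cap D_{i}\) we have
\(\operatorname{drop}_{x}\geqslant1\), and the largest slope
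\(r_{i}-1\) is at most \(\Sw_{x}\).  By the
Grothendieck--Ogg--Shafarevich formula, the conductor divisor \(R\) of
\(\cG\) satisfies
\[
\deg R\leqslant\sum_{x\in\Sigma\cap D}(\operatorname{drop}_{x}+\Sw_{x})
=2\rk\cG-\chi(\Sigma;\mathcal{M})\leqslant2a+b .
\]
As \(\cP\) is a quotient of \(j_{!}\cG[n]\),
Theorem~\ref{theorem:general}(b) applies.
\end{proof}

\subsubsection*{The optimal bound on affine space}

Say that a lisse sheaf on \(\mathbb{A}^{n}\) has \emph{order at most
\(c\)} if its slopes are at most \(ce\) on every test curve meeting the
hyperplane at infinity with multiplicity \(e\).  By Hu's theorem, the
sheaf in Theorem~\ref{theorem:affine} has this property.  So does
\(\cL_{\psi}(g)\) when \(\deg g\leqslant c\).  The property is preserved
by duals, tensor products, external products and restriction to affine
subspaces.  We prove the theorem for all sheaves of order at most \(c\).

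\begin{lemma}\label{lemma:lower}
Let \(c\geqslant2\) be prime to \(p\), and let \(\cP\) be perverse on
\(\mathbb{A}^{n}\), of generic rank \(r\).  There is a polynomial
\(g=\sum s_{i}t_{i}^{c}\) in the coordinates \(t_{i}\) such that
\(\dim\HH^{0}_{c}(\mathbb{A}^{n};\cP\otimes\cL_{\psi}(g))\geqslant(c-1)^{n}r\).
\end{lemma}

\begin{proof}
We use induction on \(n\), the case \(n=0\) being trivial.  Let \(\pi\)
forget \(t_{n}\), and put
\(\cP_{s}={}^{p}\mathcal{H}^{0}R\pi_{!}(\cP\otimes\cL_{\psi}(st_{n}^{c}))\).

Consider the geometric generic fibre of \(\pi\).  An irreducible
representation of inertia at infinity has slope less than \(c\) after
twisting by \(\cL_{\psi}(st_{n}^{c})\) for at most one \(s\), because
the ratio of two such twists has slope \(c\).  So for all but finitely
many \(s\in k\), the Swan conductor at infinity of the twisted sheaf is
at least \(cr\).  By the Grothendieck--Ogg--Shafarevich formula,
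\(\cP_{s}\) then has generic rank at least \((c-1)r\).

Direct image with compact support along an affine morphism is left
\(t\)-exact.  Thus, for every \(g'\in k[t_{1},\ldots,t_{n-1}]\),
\[
\HH^{0}_{c}(\mathbb{A}^{n};\cP\otimes\cL_{\psi}(g'+st_{n}^{c}))
=\HH^{0}_{c}(\mathbb{A}^{n-1};\cP_{s}\otimes\cL_{\psi}(g')).
\]
Apply the inductive hypothesis to \(\cP_{s}\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:affine}]
Let \(\cF\) have rank \(r\) and order at most \(c\).  For \(m\) prime to
\(p\), let \(\varphi_{m}\) raise each coordinate of \(\mathbb{A}^{n}\)
to the \(m\)-th power.  Then \(\varphi_{m}^{*}\cF\) has order at most
\(cm\).  It therefore satisfies \eqref{eq:bounded} with \(R\) equal to
\(cm+1\) times the hyperplane at infinity.  By \eqref{eq:tame} and
Theorem~\ref{theorem:general}(a),
\[
\Bigl|\sum_{I\subset\{1,\ldots,n\}}m^{|I|}\chi(\mathbb{G}_{\mathrm{m}}^{I};\cF)\Bigr|
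=|\chi(\mathbb{A}^{n};\varphi_{m}^{*}\cF)|\leqslant(cm+1)^{n}r .
\]
Letting \(m\to\infty\), we find that
\begin{equation}\label{eq:torus}
|\chi(\mathbb{G}_{\mathrm{m}}^{n};\cF)|\leqslant c^{n}r .
\end{equation}

Now let \(g\) be a general polynomial of degree at most \(c\).  By
Lemma~\ref{lemma:special}, the compactly supported cohomology of
\(\cF\otimes\cL_{\psi}(g)\) on the coordinate subspace
\(\mathbb{A}^{I}\) is concentrated in degree \(|I|\).  Let \(y_{I}\) be
its dimension.  Lemmas~\ref{lemma:special} and~\ref{lemma:lower} give
\(y_{I}\geqslant(c-1)^{|I|}r\).  By inclusion--exclusion, and by
\eqref{eq:torus} for the twisted sheaf,
\[
c^{n}r=\sum_{I}(c-1)^{|I|}r\leqslant\sum_{I}y_{I}
=(-1)^{n}\chi(\mathbb{G}_{\mathrm{m}}^{n};\cF\otimes\cL_{\psi}(g))\leqslant c^{n}r .
\]
So \(y_{I}=(c-1)^{|I|}r\) for every \(I\).  Specializing \(g\) to \(0\)
with Lemma~\ref{lemma:special}, we get
\(\dim\HH^{n}_{c}(\mathbb{A}^{n};\cF)\leqslant(c-1)^{n}r\).

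Apply this to the restrictions of \(\cF^{\vee}\) to affine subspaces.
By Poincar\'e duality and Lemma~\ref{lemma:katz},
\[
B(\mathbb{A}^{n},\cF)\leqslant\sum_{i=0}^{n}(c-1)^{i}r\leqslant(n+1)(c-1)^{n}r .
\]
The external power \(\cF^{\boxtimes a}\) on \(\mathbb{A}^{an}\) also has
order at most \(c\).  By the K\"unneth formula,
\[
B(\mathbb{A}^{n},\cF)^{a}\leqslant(an+1)(c-1)^{an}r^{a}.
\]
Take \(a\)-th roots and let \(a\to\infty\).
\end{proof}

\end{document}
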